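\documentclass{amsart}
\usepackage{amsthm,amssymb,amsfonts,enumitem}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\mr}{\mathrm}
\newcommand{\ind}{\mr{ind}}
\newcommand{\Ind}{\mr{Ind}}
\newcommand{\Cl}{\mr{Cl}}
\newcommand{\Sel}{\mr{Sel}}
\newcommand{\Gal}{\mr{Gal}}
\newcommand{\GL}{\mr{GL}}
\newcommand{\SL}{\mr{SL}}
\newcommand{\PGL}{\mr{PGL}}
\newcommand{\nm}{\mr{N}}
\newcommand{\tor}{\mr{tor}}
\newcommand{\sol}{\mr{sol}}
\newcommand{\irr}{\mr{irr}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lessapprox}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
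\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title[Counting solvable Artin representations and algebraic tori]{Counting solvable Artin representations and algebraic tori over $\bQ$ by Artin conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the $n$-dimensional Artin representations of $\bQ$ with solvable image and conductor at most $X$. For every $n$ we prove that their number is $X^{2+o(1)}$. Using the recently obtained zero-free half-plane for Dedekind zeta functions, we prove that it is asymptotic to $c_nX^2(\log X)^{n-1}$ with an explicit constant $c_n$. For solvable groups, this establishes the complex counterpart of Lee's conjecture on algebraic tori and answers Rohrlich's question on the density of self-dual representations. We also prove that, in every dimension, there are $O(X^{2+\ve})$ tori over $\bQ$ with solvable splitting field and conductor at most $X$. The conjectured bound $O(X^{1+\ve})$ holds for those which are simple and have endomorphisms other than $\bZ$, and for those which split over a Galois extension of odd degree.
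\end{abstract}
\maketitle

\section{Introduction} \label{Sec1}

\subsection{Counting number fields and algebraic tori} \label{Sub11}

For a number field $K$, write $D_K$ for the absolute value of its discriminant and $G_K$ for its absolute Galois group. The number of fields of degree $n$ with $D_K\le X$ is expected to grow linearly in $X$. This is known for $n\le5$ \cite{DH71,Bha05,Bha10}. In general the number is $O_n(X^{c(\log n)^2})$ by Lemke Oliver--Thorne \cite{LOT22}. For solvable Galois groups, Alberts \cite{Alb20} bounded the count in terms of torsion in class groups, and Lemke Oliver \cite{LO23} obtained exponents which do not grow with the degree.

Lee \cite{Lee21} placed this problem in a larger one. An $n$-dimensional torus $T$ over $\bQ$ is the same as a representation $G_\bQ\to\GL_n(\bZ)$ with finite image. Let $C(T)$ be the Artin conductor of this representation, so that $C(\mr{R}_{K/\bQ}\mathbb{G}_m)=D_K$. Let $N_n^{\tor}(X)$ count the $n$-dimensional tori with $C(T)\le X$ up to isomorphism, and let $N_n^{\tor}(X;H)$ count those whose image is conjugate to $H\le\GL_n(\bZ)$.

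\begin{conjecture}[Lee \cite{Lee21}] \label{conj1a}
For each $n\ge1$, the ratio $N_n^{\tor}(X)/(X(\log X)^{n-1})$ tends to a positive constant.
\end{conjecture}

The conjecture follows from the weighted form of Malle's conjecture proposed in \cite{EV05}. Lee proved that $N_n^{\tor}(X)\ll X^{1+\ve}$ for $n=2,3$ by treating the groups $H$ one at a time \cite{Lee21,Lee23}. For general $n$ he proved that $N_n^{\tor}(X)\ll_n X^{\exp(c(\log n)^2)}$ \cite{Lee26}. His bound for an individual irreducible group $H$ \cite[Theorem 1.3]{Lee26} has exponent at least $n/2$, whether or not $H$ is solvable.

\subsection{Counting Artin representations by conductor} \label{Sub12}

Replacing $\GL_n(\bZ)$ by $\GL_n(\bC)$ leads to a problem studied by Rohrlich \cite{Roh13}. Now infinitely many finite groups occur in each dimension. There are $\sim\frac{18}{\pi^4}X^2$ characters of conductor at most $X$, so the number of sums of $n$ characters with conductor at most $X$ is asymptotic to
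\begin{equation} \label{eq1a}
c_nX^2(\log X)^{n-1},\qquad c_n:=\frac{1}{2\cdot n!\,(n-1)!}\left(\frac{36}{\pi^4}\right)^n .
\end{equation}
The counterpart of Conjecture \ref{conj1a} is that \eqref{eq1a} counts all $n$-dimensional Artin representations. Rohrlich asked whether the self-dual representations have density zero in each dimension, and proved this for $n=2$. Karnataki \cite{Kar17} proved it for $n=3$.

Let $N_n^{\sol}(X)$ be the number of isomorphism classes of $n$-dimensional Artin representations of $G_\bQ$ with solvable image and conductor at most $X$. For a number field $K$, let $N_{K,n}^{\irr}(X)$ be the number of irreducible $n$-dimensional Artin representations of $G_K$ with solvable image whose conductor has norm at most $X$.

\subsection{Main results and the structure of the paper} \label{Sub13}

We determine the growth of $N_n^{\sol}(X)$ for all $n$. The sharpest forms of our results use the following statement.
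\begin{enumerate}
\item[(Z)] There is a constant $\sigma_0<1$ such that $\zeta_L(s)\ne0$ for every number field $L$ and every $s$ with $\mr{Re}(s)>\sigma_0$.
\end{enumerate}
Statement (Z) is contained in the main theorem of Liu \cite{Liu26}, with $\sigma_0=7/8$. That paper builds on \cite{Ope26} and on work of Cureton and Thorner, who obtained $\sigma_0=31/32$. Since these are recent preprints, we indicate which of our results depend on them.

\begin{theorem} \label{thm1b}
(Theorems \ref{thm5a} and \ref{thm5b}) Let $n\ge1$ and let $K$ be a number field.
\begin{enumerate}
\item Without (Z), we have $N_{K,n}^{\irr}(X)\ll_{K,n,\ve}X^{2+\ve}$ and $N_n^{\sol}(X)=X^{2+o(1)}$.
\item With (Z), we have $N_{K,n}^{\irr}(X)\ll_{K,n}X^2$ and
$$N_n^{\sol}(X)\sim c_nX^2(\log X)^{n-1}.$$
Among the representations counted by $N_n^{\sol}(X)$, those which are non-abelian or self-dual have density zero.
\end{enumerate}
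\end{theorem}

\begin{theorem} \label{thm1c}
(Theorem \ref{thm5c}) Let $H\le\GL_n(\bZ)$ be a finite solvable group which commutes with a subfield of $\mr{M}_n(\bQ)$ of degree $d\ge1$. Then
$$N_n^{\tor}(X;H)\ll_{n,\ve}X^{2/d+\ve}.$$
If $|H|$ is odd, then $N_n^{\tor}(X;H)\ll_{n,\ve}X^{1+\ve}$. With (Z), one may replace $\ve$ in both bounds by $-\delta$ for some $\delta=\delta(n)>0$.
\end{theorem}

The case $d=1$ gives the exponent $2$ for all tori with solvable splitting field. For a simple torus with $\mr{End}(T)\ne\bZ$ one can take $d\ge2$, which gives the bound required by Conjecture \ref{conj1a}. We do not prove Conjecture \ref{conj1a} itself. Already for the Weyl group of type $F_4$ in $\GL_4(\bZ)$, our method gives only an exponent close to $2$.

We now explain where the difficulty lies. An irreducible representation is induced from a primitive representation of some field $K$, and $K$ varies. So every estimate must be uniform in $K$, with a prescribed power of $D_K$. A solvable extension is built from abelian layers, and the number of choices for a layer is controlled by torsion in a class group. Applying the usual class number bound to each layer loses far too much.

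In Section \ref{Sec2} we bound a layer by the class number of a \emph{torus} of small dimension, in the spirit of Tsimerman's transfer principle \cite{Tsi12}. Layers of coprime orders can then share a single class number. Kl\"uners \cite{Klu06} used this idea for $S_4$-quartic fields.

One primitive group resists this method, namely the Hessian group $\bF_3^2\rtimes\SL_2(3)\le\PGL_3(\bC)$. It needs an essentially optimal count of $A_4$-extensions which is uniform in the base field. We prove such a count in Section \ref{Sec3}. In Section \ref{Sec4} we treat all solvable groups by a simultaneous induction on permutation, projective and linear groups. The main theorems are deduced in Section \ref{Sec5}.

\section{Preliminaries} \label{Sec2}

\subsection{Weights and admissible pairs} \label{Sub21}

In Sections \ref{Sec2}--\ref{Sec4}, implied constants depend only on $\ve$, on the degrees of the number fields, and on the finite groups and modules involved. They never depend on discriminants.

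To prove both versions of our results at once, we use the following convention. \emph{Without (Z), the symbol $\theta$ means $1$. With (Z), it means a constant less than $1$, which may increase from one occurrence to the next.} It depends on the same data as the implied constants, except for $\ve$.

A \emph{weight} on a finite group $G$ is a function $w:G\to\bR_{\ge0}$ such that $w(1)=0$ and $w(g)$ depends only on the conjugacy class of $\langle g\rangle$. We use four weights.
\begin{itemize}
\item $\be(g):=1$ for $g\ne1$.
\item For $G\le S_n$, $\ind(g)$ is $n$ minus the number of cycles of $g$.
\item For a representation $W$ of $G$ in characteristic $0$, $a_W(g):=\dim W-\dim W^g$. We write $a(g)$ for the natural representation of $G\le\GL_n(\bC)$.
\item For $G\le\PGL_n(\bC)$, $c(g)$ is $n$ minus the largest multiplicity of an eigenvalue of a lift of $g$.
\end{itemize}
The following remark will be used without comment. Suppose that $w_1+w_2\le w$, and that the inequality is strict at every $g\ne1$ with $w_2(g)=0$. Then $w_1+\theta w_2\le\theta w$, with a new $\theta$ on the right.

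Let $\varphi:G_K\to G$ be a homomorphism. For a prime $\fp\nmid|G|$, let $g_\fp$ generate the image of an inertia group at $\fp$, and put
$$\nm_w(\varphi):=\prod_{\fp\nmid|G|}\nm\fp^{\,w(g_\fp)}.$$
The primes dividing a fixed integer contribute a bounded factor to discriminants and conductors. So up to bounded factors, $\nm_{\ind}(\varphi)$ and $\nm_{a_W}(\varphi)$ are the norms of the relative discriminant and of the Artin conductor of $W$. We call a pair $(w,\kappa)$ \emph{admissible for $G$} if
$$\sum_{\varphi:G_K\twoheadrightarrow G}\nm_{w+\ve\be}(\varphi)^{-1}\ll D_K^{\kappa+\ve}$$
for every number field $K$ and every $\ve>0$.

We will often use three elementary estimates. An ideal of norm at most $Y$ has $O(Y^\ve)$ divisors. There are $O(Y^{1+\ve})$ such ideals. Finally, $\zeta_K(1+\ve)\ll1$.

\subsection{Class groups of tori} \label{Sub22}

Let $T$ be a torus over $\bQ$ of bounded dimension. Let $U=\prod_vU_v$ be the maximal compact subgroup of $T(\bA)$, and put $\mathcal{C}_T:=T(\bA)^1/T(\bQ)U$. The component group of $\mathcal{C}_T$ is the class group $\Cl_T$. The identity component is a real torus whose volume is the regulator. The Brauer--Siegel theorem for tori \cite[Section 4]{Tsi12} gives
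\begin{equation} \label{eq2a}
\mr{vol}(\mathcal{C}_T)\ll C(T)^{1/2+\ve}.
\end{equation}
By Northcott's theorem, a ball $\mathcal{B}$ of a small fixed radius in the Lie algebra injects into $\mathcal{C}_T$. The next result adapts an argument of Ellenberg and Venkatesh \cite{EV07}. It is the only place where (Z) is used.

\begin{proposition} \label{prop2a}
For a fixed integer $\ell\ge1$, we have $|\Cl_T[\ell]|\ll C(T)^{\theta/2+\ve}$.
\end{proposition}

\begin{proof}
For $\theta=1$ this follows from \eqref{eq2a}, since $\mr{vol}(\mathcal{B})\gg1$. Assume (Z), and let $L$ be the splitting field of $T$. We have $C(T)\le D_L^{\dim T}$, so we may assume that $D_L$ is large. Put $Y:=D_L^\delta$ for a small $\delta>0$. By (Z) and the explicit formula, $\gg Y/\log Y$ primes $p\le Y$ split completely in $L$.

Fix a cocharacter $\mu$ of $T$ with trivial stabilizer in $\Gal(L/\bQ)$. For each such $p$, choose an embedding $L\to\bQ_p$. Choose $x_p\in T(\bA)^1$ with component $\mu(p)$ at $p$, component $1$ at the other primes, and an archimedean component of logarithmic size $O(\log p)$. Each component of $\mathcal{C}_T$ lying in $\Cl_T[\ell]$ contains an element $t$ with $t^\ell=1$; choose one in each.

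We claim that the sets $x_pt\mathcal{B}$ are disjoint. If not, then there are $p\ne p'$ and $y\in T(\bQ)$ such that $y$ equals $(x_p/x_{p'})^\ell$ up to $U$ and a bounded archimedean factor. As $\chi$ runs over a basis of $X^*(T)$, the numbers $\chi(y)\in L$ have logarithmic height $O(\log Y)$. Their valuations at the chosen prime above $p$ are $\ell\langle\chi,\mu\rangle$. Hence an automorphism which fixes all of them fixes $\mu$, and so they generate $L$. This gives $\log D_L\ll\log Y$, which is false for small $\delta$. Therefore $|\Cl_T[\ell]|\cdot Y/\log Y\ll\mr{vol}(\mathcal{C}_T)$.
\end{proof}

Let $W$ be a $\bQ[G]$-module and $M$ a finite $G$-module. We say that $W$ \emph{carries} $M$ if $M\cong\Lambda'/\Lambda$ for some $G$-stable lattices $\Lambda\subset\Lambda'$ in $W$. In that case $W$ carries every submodule of $M$. It also carries each composition factor of $\Lambda/p\Lambda$, for every prime $p$. Lattices can be chosen independently at different primes, so
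\begin{equation} \label{eq2b}
\text{if $W$ carries two modules of coprime orders, then it carries their direct sum.}
\end{equation}

\begin{proposition} \label{prop2b}
Suppose that $W$ carries $M$. Let $\varphi:G_K\to G$ be unramified outside a finite set $S$ of places containing the infinite ones, and let $G_{K,S}$ be the Galois group of the maximal extension unramified outside $S$. Then
$$|H^1(G_{K,S},M)|\ll O(1)^{|S|}\left(D_K^{\dim W}\nm_{a_W}(\varphi)\right)^{\theta/2+\ve}.$$
\end{proposition}

\begin{proof}
Write $M=\Lambda'/\Lambda$, and let $T$ be the torus over $\bQ$ with character group $\Ind_{G_K}^{G_\bQ}\Lambda$. Then $C(T)\asymp D_K^{\dim W}\nm_{a_W}(\varphi)$. The module $M':=\Ind_{G_K}^{G_\bQ}M$ embeds in the dual torus $\widehat T=X^*(T)\otimes\bC^\times$. Let $S'$ consist of the places of $\bQ$ which lie below $S$ or divide $D_K$. By Shapiro's lemma, it is enough to bound $H^1(G_{\bQ,S'},M')$.

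Langlands \cite[Theorem 2]{Lan97} constructed a homomorphism from $H^1(W_\bQ,\widehat T)$ to the character group of $T(\bA)/T(\bQ)$, where $W_\bQ$ is the Weil group. It is compatible with the local correspondences, and its kernel consists of the locally trivial classes. A class in $H^1(G_{\bQ,S'},M')$ which maps into this kernel vanishes over the splitting field $L$ of $T$. It therefore comes from $H^1(\Gal(L/\bQ),M')$, which has bounded order.

The characters obtained from $H^1(G_{\bQ,S'},M')$ are killed by $\ell:=|M|$ and are trivial on $U_v$ for $v\notin S'$. Since $U_v/U_v^\ell$ has bounded order, there are at most $O(1)^{|S'|}|\Cl_T[\ell]|$ of them. Now apply Proposition \ref{prop2a}.
\end{proof}

\subsection{Constructing admissible pairs} \label{Sub23}

Let $N$ be a normal subgroup of $G$. We say that $W$ \emph{covers} $N$ if there is a series $N=N_0\supset\dots\supset N_l=1$ of normal subgroups of $G$ with abelian quotients such that $W$ carries $M:=\bigoplus_iN_{i-1}/N_i$. If $W$ carries $M^s$, we say that the formal expression $\frac1sW$ covers $N$. Its dimension and weight are $\frac1s\dim W$ and $\frac1sa_W$. A module which covers $G$ also covers every subgroup of $G$, regarded as a group in its own right.

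\begin{lemma} \label{lem2c}
Let $W$ (possibly a formal expression as above) cover $N$, and let $(w,\kappa)$ be admissible for $G/N$. Put $w'(g):=w(gN)$ for $g\notin N$ and $w'(g):=\be(g)$ for $g\in N$. Then
$$\left(w'+\tfrac\theta2a_W,\ \kappa+\tfrac12\dim W\right)$$
is admissible for $G$. In particular, if $W$ covers $G$, then $(\be+\frac\theta2a_W,\frac12\dim W)$ is admissible.
\end{lemma}

\begin{proof}
Fix $\overline\varphi:G_K\twoheadrightarrow G/N$. Fix the product $\mathfrak{n}$ of the primes $\fp\nmid|G|$ which ramify in a lift $\varphi$ but not in $\overline\varphi$. Also fix the conjugacy classes of all the groups $\langle g_\fp\rangle$. This determines a set $S$ and the number $\nm_{a_W}(\varphi)$.

The lifts to $G/N_i$ of a homomorphism $G_{K,S}\to G/N_{i-1}$, if there are any, form a torsor under $Z^1(G_{K,S},N_{i-1}/N_i)$. At each stage, choose the lift which extends to the largest number of the maps $\varphi$ being counted. This shows that their number is $\ll|H^1(G_{K,S},M)|$, where $G_{K,S}$ acts on $M$ through one of them. Bound this by applying Proposition \ref{prop2b} to $M^s$. Then sum over the $O(1)^{|S|}$ choices of conjugacy classes, over $\mathfrak{n}$, and over $\overline\varphi$.
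\end{proof}

Next let $G_1\le G$ have index $t$. Let $G_1\twoheadrightarrow\Gamma$ be a homomorphism whose kernel contains no nontrivial normal subgroup of $G$. Let $\overline G\le S_t$ be the image of $G$ acting on $G/G_1$, and $\overline g$ the image of $g$. For a cycle $\gamma$ of $\overline g$ of length $|\gamma|$ through $xG_1$, let $g_\gamma\in\Gamma$ be the image of $x^{-1}g^{|\gamma|}x$.

\begin{lemma} \label{lem2d}
\begin{enumerate}
\item If $(w_0,\kappa_0)$ is admissible for $\overline G$ and $(w_1,\kappa_1)$ is admissible for $\Gamma$, then $(w,\kappa_0+t\kappa_1)$ is admissible for $G$, where
$$w(g):=w_0(\overline g)+\kappa_1\ind(\overline g)+\sum_\gamma w_1(g_\gamma).$$
\item If $G\le\Gamma_1\times\Gamma_2$ surjects onto both factors and $(w_i,\kappa_i)$ is admissible for $\Gamma_i$, then $(w_1+w_2,\kappa_1+\kappa_2)$ is admissible for $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
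A surjection $\varphi:G_K\to G$ gives $\overline\varphi:G_K\twoheadrightarrow\overline G$, an extension $K'/K$ of degree $t$, and $\varphi_1:G_{K'}\twoheadrightarrow\Gamma$. These determine $\ker\varphi$. We have
$$D_{K'}\asymp D_K^t\nm_{\ind}(\overline\varphi),\qquad \nm_{w_1}(\varphi_1)\asymp\prod_\fp\nm\fp^{\sum_\gamma w_1((g_\fp)_\gamma)}.$$
Summing first over $\varphi_1$ and then over $\overline\varphi$ proves (1). Part (2) is immediate.
\end{proof}

\section{Counting \texorpdfstring{$A_4$}{A4}-extensions} \label{Sec3}

\begin{proposition} \label{prop3a}
The pair $(\be,2)$ is admissible for $A_4$.
\end{proposition}

For $K=\bQ$, this bounds the number of $A_4$-quartic fields of discriminant at most $X$ by $O(X^{1/2+\ve})$. The exponent in \cite{BSTTTZ20} is $0.7784\ldots$. As in that paper, we represent a $2$-torsion class by a small element of a cubic field. We then fix the coordinates of this element and let the field vary, which leads to points on a conic.

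For a cyclic cubic extension $L/K$, let $\Sel(L)\le L^\times/L^{\times2}$ consist of the classes with square norm and with even valuation at every prime. This group injects into $L^\times/K^\times L^{\times2}$. Let $G_K$ act on the Klein group $V_4\le A_4$ through $\Gal(L/K)$. Then $H^1(G_K,V_4)$ is the kernel of the norm on $L^\times/L^{\times2}$, so $|H^1(G_{K,S},V_4)|\le8^{|S|}|\Sel(L)|$.

Put $D:=D_K$, let $F\ge1$, and write $x\la y$ for $x\ll(DF)^\ve y$. It is enough to prove that
\begin{equation} \label{eq3a}
\sum_L|\Sel(L)|\la D^2F,
\end{equation}
where the conductor of $L/K$ has norm $\asymp F$. By Lemma \ref{lem2c} there are $\la D^{1/2}F$ such fields, so we may ignore the trivial classes.

\subsection{Small representatives} \label{Sub31}

Absolute values are normalized so that the product formula holds, and $q_v$ is the size of the residue field at $v$. A \emph{box} in a number field $K'$ is a set $\{x:|x|_v\le r_v\text{ for all }v\}$, where $r_v\in|K_v'^\times|_v$ and $r_v=1$ for almost all $v$. Its \emph{size} is $V:=\prod_vr_v$.

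\begin{lemma} \label{lem3b}
A box of size $V$ has $O(V)$ nonzero elements. If $V\gg D_{K'}$, it has $O(VD_{K'}^{-1/2})$ elements. If $VD_{K'}^{-1/2}$ is sufficiently large, it has a nonzero element.
\end{lemma}

\begin{proof}
A box of size less than $1$ has no nonzero element. The first claim follows by subdividing at the infinite places. For the second, apply Poisson summation to a majorant with compactly supported Fourier transform. The dual sum is over a box of size $O(D_{K'}/V)$, so it has $O(1)$ terms. The third claim is Minkowski's theorem.
\end{proof}

Let $E:=K[x]/(x^2+x+1)$, with conjugation $u\mapsto\overline u$, and let $T$ be its norm-one torus over $K$. Fix a map $E\to\overline K$, and use it to regard $u$ and $\overline u$ as elements of $\overline K$. Fix an extension of each $|\cdot|_v$ to $\overline K$.

Since $T[3]\cong\bZ/3\bZ$ and $H^1(K,T)$ is killed by $2$, the field $L$ is generated by a point $\tau$ of $T$ with $\tau^3=\beta\in T(K)$. Each $\alpha\in L$ has a unique expression
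$$\alpha=m+u\tau+\overline u\tau^{-1},\qquad z:=(m,u)\in K\times E.$$
Write $|\beta|_v=a_v^3b_v$ with $a_v,b_v\in|T(K_v)|_v$, where $b_v\in\{1,q_v,q_v^{-1}\}$ for finite $v$ and $b_v=1$ for infinite $v$. Both numbers are $1$ unless $v$ splits in $E$. Let $\ff_1$ and $\ff_2$ be the products of the primes with $b_v=q_v$ and $b_v=q_v^{-1}$, respectively. Away from $3$, the conductor of $L/K$ is $\ff:=\ff_1\ff_2$. We may assume that $\nm\ff_i\asymp F_i$, where $F_1F_2=F$.

We can multiply $\beta$ by a cube, so only the class of $a=(a_v)$ modulo $T(K)$ matters. If $E$ is a field, this class lies in $\mathcal{C}_{T'}$, where $T':=\mr{R}_{K/\bQ}T$ has conductor $\asymp D$. If $E$ is split, then
\begin{equation} \label{eq3b}
\prod_va_v\asymp(F_2/F_1)^{1/3},
\end{equation}
so the class lies within a bounded distance of a fixed translate of $\mathcal{C}_{T'}$. By \eqref{eq2a}, there are $\la D^{1/2}$ possibilities for the class, up to bounded factors at the infinite places. We therefore take $a$ from a fixed list of $\la D^{1/2}$ families, and allow $b_v\asymp1$ for infinite $v$. Put
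$$\|z\|_v:=\max(|m|_v,\ |u|_va_v,\ |\overline u|_va_v^{-1}),\qquad H(z):=\prod_v\|z\|_v.$$
Let $\alpha_1,\alpha_2,\alpha_3$ be the conjugates of $\alpha$. Fourier inversion on $\bZ/3\bZ$ gives
\begin{equation} \label{eq3c}
\max_i|\alpha_i|_v=\max(|m|_v,\ |u|_va_vb_v^{1/3},\ |\overline u|_va_v^{-1}b_v^{-1/3})
\end{equation}
for $v\nmid3\infty$. At the other places this holds up to a bounded factor.

Put $r_v:=a_v$ for finite $v$. Choose $r_v$ for infinite $v$ so that
$$\prod_vr_v=B:=c_0DF^{1/3},$$
where $c_0$ is a large constant. By Hilbert's Theorem 90, write $\beta=\pi/\overline\pi$ with $\pi\in E^\times$.

\begin{lemma} \label{lem3c}
Each class in $\Sel(L)$ has a representative $\alpha_0$ such that $\alpha:=\pi\overline\pi\alpha_0$ satisfies $\|z\|_v\le r_v$ for all $v$. For $v\nmid3\infty$ we have
\begin{equation} \label{eq3d}
|\alpha_i|_v\in r_vq_v^{2\bZ}\ \text{ if }v\nmid\ff,\qquad |\alpha_i|_v\in r_vq_v^{1/3+(2/3)\bZ}\ \text{ if }v\mid\ff.
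\end{equation}
\end{lemma}

\begin{proof}
For $v\nmid3\infty$ we have $|\pi\overline\pi|_v\in a_vb_vq_v^{2\bZ}$. This gives \eqref{eq3d} for every representative. We require that $|\alpha_i|_v\le r_v$ for $v\nmid\ff$ and $|\alpha_i|_v\le r_vq_v^{1/3}$ for $v\mid\ff$. At the places $v\mid3\infty$, we multiply these bounds by a small constant. By \eqref{eq3c} and the discreteness of the valuations, these conditions imply $\|z\|_v\le r_v$.

Replace $\alpha_0$ by $\alpha_0x^2$. By \eqref{eq3d} and the product formula, the conditions say that $x$ lies in a box in $L$ of size $\asymp(BF^{1/3})^{3/2}$. Since $D_L^{1/2}\asymp D^{3/2}F$, Lemma \ref{lem3b} provides a nonzero $x$.
\end{proof}

The triple $(a,z,\beta)$ determines $L$, and it determines the class in $\Sel(L)$ up to three choices. So it remains to count these triples. Since $\alpha_0$ has square norm, there is $y\in K$ with
\begin{equation} \label{eq3e}
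y^2=\pi\overline\pi\,\nm_{L/K}(\alpha)=u^3\pi^2+(m^3-3mu\overline u)\pi\overline\pi+\overline u^3\overline\pi^2.
\end{equation}
The right-hand side is a binary quadratic form in $(\pi,\overline\pi)$ of discriminant
$$\Delta=(m^2-4u\overline u)(m^2-u\overline u)^2.$$

\subsection{The case \texorpdfstring{$\Delta\ne0$}{of a smooth conic}} \label{Sub32}

Here $m\ne0$ or $u\overline u\ne0$, so $1\le H(z)\le B$. The next lemma is a form of Heath-Brown's estimate for conics \cite{HB97} which is uniform in $K$.

\begin{lemma} \label{lem3d}
For fixed $a$ and $z$ with $\Delta\ne0$, there are $\la1+F^{1/2}H(z)^{-3/2}$ possibilities for $\beta$.
\end{lemma}

\begin{proof}
Put $\|\pi\|_v:=\max(|\pi|_va_v^{-3/2},|\overline\pi|_va_v^{3/2})$. This equals $|\pi\overline\pi|_v^{1/2}\max(b_v,b_v^{-1})^{1/2}$, so $\prod_v\|\pi\|_v\asymp F^{1/2}$. Three distinct values of $\beta$ give three distinct points on the smooth conic \eqref{eq3e}. Their determinant $\delta:=\det(\pi_i,\overline\pi_i,y_i)$ is nonzero and $\delta^2\in K$, so $\prod_v|\delta|_v=1$. We divide the solutions into classes within which this is impossible. In the local estimates below, all implied constants equal $1$ when $v\nmid6\infty$.

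Fix $v$ and put $\lambda_v:=|\Delta|_v\|z\|_v^{-6}\ll1$. Rescale $\pi$ and $\overline\pi$ over $\overline{K_v}$ so that $\|\pi\|_v$ becomes the maximum norm. The largest coefficient of the form in \eqref{eq3e} then has size $\asymp\|z\|_v^3$. After a bounded unimodular change of variables and completing the square, the conic becomes
$$y^2=h(x_1^2-\lambda x_2^2),\qquad |h|_v\asymp\|z\|_v^3,\quad|\lambda|_v\asymp\lambda_v.$$
Put $\ell_\pm:=x_1\pm y/\sqrt h$. Then $\ell_+\ell_-=\lambda x_2^2$ and $|\ell_\pm|_v,|x_2|_v\ll\|\pi\|_v$. For finite $v$, these forms are defined over an extension of $K_v$ of bounded ramification index.

Classify the solutions by the value of $s_v:=\max(\lambda_v,|\ell_+|_v/\|\pi\|_v)$, taken up to a factor $2$ when $v$ is infinite. Since $\lambda_v\le s_v\ll1$ and $\prod_v\lambda_v=H(z)^{-6}$, the divisor bound shows that there are $\la1$ classes in all. Within a class we have $|\ell_+|_v\ll s_v\|\pi\|_v$ and $|\ell_-|_v\ll\lambda_vs_v^{-1}\|\pi\|_v$. Hence three solutions in one class satisfy
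\begin{equation} \label{eq3f}
|\delta|_v\ll\|z\|_v^3\,\lambda_v\prod_{i=1}^3\|\pi_i\|_v.
\end{equation}
The product of these bounds over all $v$ is $\asymp F^{3/2}H(z)^{-9/2}$.

We improve \eqref{eq3f} at one infinite place $v$. Choose $s\in\bC$ with $|s|_v=s_v$, and write
$$(\ell_+/s,\ s\ell_-/\lambda,\ x_2)=(\xi^2,\eta^2,\xi\eta),\qquad |\xi|_v^2,|\eta|_v^2\ll\|\pi\|_v.$$
The determinant of three such vectors is $\pm\prod_{i<j}(\xi_i\eta_j-\xi_j\eta_i)$. The point $[\xi:\eta]$ lies on a fixed circle in the Riemann sphere if $v$ is real. If $v$ is complex, then $|\cdot|_v$ is the square of the usual absolute value. In both cases, for any $R\ge1$ we can split the class into $O(R)$ parts on which
$$|\xi_i\eta_j-\xi_j\eta_i|_v\ll R^{-1}\|\pi_i\|_v^{1/2}\|\pi_j\|_v^{1/2}.$$
This gains a factor $R^{-3}$ in \eqref{eq3f}. If $R$ is a large multiple of $1+F^{1/2}H(z)^{-3/2}$, then each part contains at most two values of $\beta$.
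\end{proof}

We now sum this bound over $z$, with $a$ fixed. The element $m$ lies in a box of size $B$. If $E$ is a field, then $D_E\asymp D^2$ and $u$ lies in a box of size $\asymp B^2$. If $E$ is split, then \eqref{eq3b} shows that $u$ and $\overline u$ lie in boxes in $K$ of sizes $\asymp B(F_1/F_2)^{\pm1/3}\gg D$. By Lemma \ref{lem3b}, the number of $z$ is
$$\ll B^3D^{-3/2}\ll D^{3/2}F.$$

For the second term of Lemma \ref{lem3d}, fix a dyadic range $H(z)\asymp B'$. Let $\fc$ be the ideal prime to $3$ such that $\|z\|_v=r_v|\fc|_v$ for $v\nmid3\infty$. Then $\nm\fc\ll B/B'$. There are $\la1$ choices for the values $\|z\|_v$ with $v\mid3\infty$, up to bounded factors.

\begin{enumerate}[label=(\roman*)]
\item Suppose that $u\overline u\ne0$. By Lemma \ref{lem3b}, there are $\la B'^3$ elements $z$ for each $\fc$. The contribution is
$$\la(B/B')\,B'^3\,F^{1/2}B'^{-3/2}\le B^{3/2}F^{1/2}\ll D^{3/2}F.$$

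\item Suppose that $u\overline u=0$. The class is nontrivial, so $\alpha\notin K$. Hence $E$ is split, and by symmetry we may assume that $\overline u=0$ and $mu\ne0$ in $K$. By \eqref{eq3c} and \eqref{eq3d}, $\fc$ has even exponent at each $v\nmid\ff$. The same holds at each $v\mid\ff_1$ with $|u|_va_v\ge|m|_v$. So $\fc=\fc_1\fc_2\mathfrak{s}^2$ with $\fc_i\mid\ff_i$, and $|u|_va_v\le\|z\|_v/q_v$ for $v\mid\fc_1$.

For given $\fc_1,\fc_2,\mathfrak{s}$, there are $\la B'^2(F_1/F_2)^{1/3}/\nm\fc_1$ elements $z$. The number of pairs $(\fc_2,\mathfrak{s})$ is $\la(F_2B/B')^{1/2}$. Summing over $\fc_1$, we obtain a contribution
$$\la(F_2B)^{1/2}(F_1/F_2)^{1/3}F^{1/2}\ll D^{1/2}F^{2/3}F_1^{1/3}F_2^{1/6}\ll D^{1/2}F.$$
\end{enumerate}
Summing over $a$, the triples with $\Delta\ne0$ contribute $\la D^2F$ to \eqref{eq3a}.

\subsection{The case \texorpdfstring{$\Delta=0$}{of a singular conic}} \label{Sub33}

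If $m=0$, then $u\overline u=0$. So $E$ is split and $\alpha\in K^\times\tau^{\pm1}\subset K^\times L^{\times2}$. If $m^2=4u\overline u\ne0$, put $t:=2u\tau/m$. Then $\alpha=\frac m2(2+t+t^{-1})$ and
$$(2+t+t^{-1})(t-1+t^{-1})^2=2+t^3+t^{-3}\in K^\times.$$
In both cases the class is trivial.

It remains to treat $m^2=u\overline u\ne0$. Put $t:=u\tau/m$ and $s:=t^3\in T(K)$. Then $\alpha=m(1+t+t^{-1})$, so it is enough to count the elements $s$. For $x\in T(K)\setminus\{1\}$, put
$$\mathsf{H}(x):=\prod_v\max(|x|_v,|x|_v^{-1}),\qquad\rho_v(x):=\min(1,|x-1|_v).$$
The product formula for $(x-1)(x^{-1}-1)$ gives
\begin{equation} \label{eq3g}
\prod_v\rho_v(x)\asymp\mathsf{H}(x)^{-1/2}.
\end{equation}

Fix dyadic ranges $H(z)\asymp B'$ and $\mathsf{H}(s)\asymp Y$. We have $|s|_v=d_v^3b_v$, where $d_v:=|u/m|_va_v$ and $\prod_v\max(d_v,d_v^{-1})=H(z)$. Since $|3j\pm1|\ge|j|+1$ for all $j\in\bZ$,
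$$FB'\ll Y\ll FB'^3.$$
There are $\la B'$ possibilities for $(d_v)$, up to bounded factors at the infinite places. This count does not require fixing $a$.

Suppose that $v\nmid3\infty$ and $\rho_v(s)<1$. Then $v\nmid\ff$, and exactly one conjugate of $t$ is congruent to $1$. So the conjugates of $\alpha/m$ have absolute values $1,\rho_v(s),\rho_v(s)$. By \eqref{eq3d}, $\rho_v(s)$ is an even power of $q_v$. Hence \eqref{eq3g} leaves $\la Y^{1/4}$ possibilities for $(\rho_v(s))$, again up to bounded factors at the infinite places.

If $s\ne s'$ have the same $(d_v)$ and $(\rho_v)$, then $\mathsf{H}(s/s')\ll F^2$ and $\prod_v\rho_v(s/s')\ll Y^{-1/2}$. Splitting the range of $s$ at one infinite place into $O(R)$ parts gains a factor $R^{-1}$ in the last bound. If $R$ is a large multiple of $1+FY^{-1/2}$, this contradicts \eqref{eq3g} for $s/s'$. So the number of $s$ is
$$\la B'Y^{1/4}(1+FY^{-1/2})\ll B^{7/4}F^{1/4}+(BF)^{3/4}\ll D^2F.$$
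This proves \eqref{eq3a} and Proposition \ref{prop3a}. \qed

\section{Counting solvable extensions} \label{Sec4}

A subgroup of $\PGL_n(\bC)$ is called \emph{primitive} if its preimage in $\GL_n(\bC)$ is irreducible and primitive.

\begin{theorem} \label{thm4a}
Let $G$ be a finite solvable group.
\begin{enumerate}
\item[($\mr{A}_n$)] If $G\le S_n$ is transitive, then $(\frac32\theta\,\ind,\frac32(n-1))$ is admissible.
\item[($\mr{B}_n$)] If $G\le\PGL_n(\bC)$ is primitive, then $(2\theta c,2n-2)$ is admissible.
\item[($\mr{C}_n$)] If $G\le\GL_n(\bC)$ is irreducible, then $(2\theta a,2n-\frac32)$ is admissible. For arbitrary $G\le\GL_n(\bC)$, the pair $(2\theta a,2n)$ is admissible.
\end{enumerate}
\end{theorem}

We prove ($\mr{A}_n$), ($\mr{B}_n$) and ($\mr{C}_n$) in this order, assuming all three for smaller $n$. The statements ($\mr{A}_1$) and ($\mr{B}_1$) are trivial.

\subsection{Covering modules} \label{Sub41}

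Each group in Table \ref{Table} is covered by $W\oplus\bQ^j$, where the action on $\bQ^j$ is trivial. Here $F_{20}=C_5\rtimes C_4$. The module $U$ is the two-dimensional irreducible representation of $S_4=\PGL_2(3)$. The module $U'$ is spanned by symbols $[x]$ for $0\ne x\in\bF_3^2$, with $[-x]=-[x]$.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Group & $W$ & Quotients carried by $W$ & $\dim W$ & $j$\\ \hline
$S_4$ & $U$ & $V_4,\ C_3$ & 2 & 1\\ \hline
$S_4\wr C_2$ & $U\oplus U$ & $V_4^2,\ C_3^2$ & 4 & 3\\ \hline
$F_{20}$ & $\bQ(i)$ & $C_5$ & 2 & 1\\ \hline
$\bF_{16}.Q$ with $C_5\le Q\le F_{20}$ & $\bQ(\zeta_5)$ & $\bF_{16},\ C_5$ & 4 & 1\\ \hline
$\mr{A\Gamma L}_1(8)$ & $\bQ(\zeta_7)$ & $\bF_8,\ C_7$ & 6 & 1\\ \hline
$\mr{AGL}_2(3)$ & $U'\oplus U$ & $\bF_3^2,\ V_4,\ C_3$ & 6 & 2\\ \hline
$\mr{A\Gamma L}_1(16)$ & $\bQ(\zeta_{15})\oplus\bQ[C_4]$ & $\bF_{16},\ C_{15}$ & 12 & 1\\ \hline
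\end{tabular}
\vspace{1mm}
\caption{Covering modules of some small groups}
\label{Table}
\end{table}

The entries follow from \eqref{eq2b}. For instance, $U$ has the composition factor $V_4$ modulo $2$ and the sign character modulo $3$. On $\bQ(\zeta_N)$, the groups act by roots of unity and Galois automorphisms. The module $\bF_8$ or $\bF_{16}$ is a residue field of $\bZ[\zeta_N]$, and for prime $N$ we have $C_N\cong(1-\zeta_N)/(1-\zeta_N)^2$.

For large groups we lift modular representations to characteristic $0$. Let $Q$ be solvable. By the Fong--Swan theorem, a faithful simple $\bF_p[Q]$-module of dimension $k$ gives an embedding $Q\le\GL_k(\bC)$. We also need two finer results.
\begin{itemize}
\item (Isaacs \cite{Isa84}) There is a Galois-stable set of irreducible characters of $Q$ which restricts bijectively to the irreducible $p$-Brauer characters. Their values lie in cyclotomic fields of conductor prime to $p$.
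\item (Amit--Chillag \cite{AC86}) If $\chi$ is an irreducible character of $Q$ and $N$ is minimal with $\bQ(\chi)\subset\bQ(\zeta_N)$, then $Q$ has an element of order $N$.
\end{itemize}

\begin{lemma} \label{lem4b}
Let $Q\le\mr{Sp}_{2k}(p)$ be solvable and irreducible on $A=\bF_p^{2k}$. Put $\nu(x):=2^x$ if $p=2$ and $\nu(x):=(p^x+1)/2$ if $p$ is odd. Then there are integers $s,r\ge1$ and a faithful $\bQ[Q]$-module of dimension $sr$ carrying $A^s$, such that
$$2k\mid r\quad\text{and}\quad r\le\nu(k).$$
If $p=2$ and $Q$ is a $\{2,3\}$-group, then $r=2k$.
\end{lemma}

\begin{proof}
Let $\chi$ be the lift, in Isaacs's set, of a constituent of $A\otimes\overline{\bF}_p$. Let $N$ be as above, so $p\nmid N$. Put $\Sigma:=\langle p,-1\rangle\le(\bZ/N\bZ)^\times$. Since $A$ is self-dual, the $\Sigma$-orbit of $\chi$ consists exactly of the lifts of the constituents of $A\otimes\overline{\bF}_p$. Let $\psi$ be their sum. It has degree $2k$ and takes values in $\bQ_p$.

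The projective cover of $A$ over $\bZ_p[Q]$ contains each constituent of $\psi$ exactly once. Hence $\psi$ is afforded by a $\bZ_p[Q]$-lattice with reduction $A$. Some multiple $s$ of the sum of all Galois conjugates of $\chi$ is the character of a $\bQ[Q]$-module. This module contains $s$ copies of $\psi$ over $\bQ_p$, so it carries $A^s$. Its dimension is $sr$, where $r/2k$ is the number of $\Sigma$-orbits of conjugates of $\chi$. Thus
$$r\le2k\,\phi(N)/|\Sigma|,$$
where $\phi$ is Euler's function. The last claim follows, since $2$ is a primitive root modulo every power of $3$.

If $N\le2$, then $r=2k\le\nu(k)$. Otherwise $|\Sigma|=2j$ and $N\mid p^j\pm1$, so $\phi(N)\le\nu(j)$. On the other hand, an element of $Q$ of order $N$ lies in a maximal torus $\prod_iC_{p^{k_i}\pm1}$ with $\sum_ik_i=k$. Hence $\phi(N)\le\prod_i\nu(k_i)\le\nu(k)$. Since $\nu(x)/x$ is nondecreasing on the positive integers,
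\[r\le\frac kj\,\nu(\min(j,k))\le\nu(k).\qedhere\]
\end{proof}

\subsection{Permutation groups} \label{Sub42}

We prove ($\mr{A}_n$). Suppose first that $G$ has $t$ blocks of size $m$, where $1<m<n$. Then $\ind(g)=m\,\ind(\overline g)+\sum_\gamma\ind(g_\gamma)$. So ($\mr{A}_n$) follows from ($\mr{A}_t$), ($\mr{A}_m$) and Lemma \ref{lem2d}(1).

Otherwise $G=V\rtimes Q$, where $V=\bF_p^k$, $n=p^k$ and $Q\le\GL(V)$ is irreducible. For $g\ne1$ we have $\ind(g)\ge\frac12n(1-1/p)$. The permutation module $W:=\bQ[V\setminus\{0\}]$ of $Q$ carries $V$. An affine map has at most as many fixed points as its linear part. Averaging over the powers of $g$ gives $a_W(g)\le\ind(g)$.

By ($\mr{C}_k$), the pair $(2k\theta\be,2k)$ is admissible for $Q$. Lemma \ref{lem2c} now proves ($\mr{A}_n$) whenever $\ind(g)\ge2k$ for all $g\ne1$. This leaves $n\in\{2,3,4,8,9,16,32\}$.

For $n=2$, the pair $(\be,\frac12)$ is admissible. For $n=3,4$, the first row of Table \ref{Table} gives $(\be+\frac\theta2a_U,\frac32)$. This suffices because $a_U=1$ on transpositions.

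For $n=8,16,32$, we have $G\le\mr{A\Gamma L}_1(n)$, or else $n=16$ and $G\le S_4\wr C_2$ \cite[Section 2]{MW93}. A nontrivial element of $\mr{A\Gamma L}_1(n)$ fixes at most $2,4,2$ points, respectively. For $n=32$ this gives $\ind\ge15>2k$. There remain the subgroups of
$$\mr{A\Gamma L}_1(8),\quad\mr{AGL}_2(3),\quad\mr{A\Gamma L}_1(16),\quad S_4\wr C_2.$$
Their nontrivial elements have index at least $3,3,6,4$, respectively. Table \ref{Table} gives weights at most $4,4,7,3$, with $\kappa\le\frac{13}2$. This proves ($\mr{A}_n$).

\subsection{Primitive projective groups} \label{Sub43}

We prove ($\mr{B}_n$) for $n\ge2$. If $g_i$ acts in dimension $n_i$, then
\begin{equation} \label{eq4a}
c(g_1\otimes g_2)\ge\max(n_2c(g_1),\ n_1c(g_2)).
\end{equation}
Let $A$ be a minimal normal subgroup of $G$. By primitivity, the commutator pairing on $A$ is nondegenerate. So $|A|=p^{2k}$, and the preimage of $A$ acts by copies of one irreducible representation of dimension $p^k$.

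If $p^k<n$, then $G$ preserves a decomposition $\bC^n=\bC^{n_1}\otimes\bC^{n_2}$ with $n_i\ge2$, and it is primitive on both factors. By \eqref{eq4a}, $c(g)\ge c(g_1)+c(g_2)$. So ($\mr{B}_n$) follows from Lemma \ref{lem2d}(2).

From now on $n=p^k$. Then $Q:=G/A$ is an irreducible subgroup of $\mr{Sp}(A)$. For $g\ne1$ we have
\begin{equation} \label{eq4b}
2c(g)\ge n(1-1/p)\qquad\text{and}\qquad2c(g)\ge n-|A^g|^{1/2}.
\end{equation}
For the first inequality, note that $c(x)=n(1-1/p)$ for $1\ne x\in A$, and that $c([g,x])\le2c(g)$. For the second, conjugation by $g$ acts monomially on a basis of $\mr{M}_n(\bC)$ indexed by $A$. So a unitary lift of $g$ satisfies $n-2c(g)\le|\mr{tr}\,g|\le|A^g|^{1/2}$.

Lemma \ref{lem4b} gives a formal expression $W_A$ of dimension $r$ which covers $A$. If $2k<n$, then $(4k\theta\be,4k)$ is admissible for $Q$ by ($\mr{C}_{2k}$). By Lemma \ref{lem2c}, it is then enough to check that
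\begin{equation} \label{eq4c}
4k+r/2\le2c(g)\quad\text{for all }g\notin A.
\end{equation}
Indeed, this also gives $\kappa\le2n-2$, because $c(g)\le n-1$.

\subsubsection*{Case 1: $p$ is odd}
We have $4k+(n+1)/4\le n(1-1/p)$ unless $n\in\{3,5,9,27\}$. For $n=27$, Lemma \ref{lem4b} gives $r\le12$, so \eqref{eq4c} still holds.

Let $n=3$. Then $Q$ is $C_4$, the quaternion group, or $\SL_2(3)$. By Proposition \ref{prop3a} and Lemma \ref{lem2c}, the pair $(\be,\frac52)$ is admissible for $Q$. The group $\SL_2(3)$ acts on the rational quaternions $W$ as the units of the Hurwitz order. This order modulo $3$ is $\mr{M}_2(\bF_3)\cong A^2$, so $\frac12W$ covers $A$. Hence $((1+\theta)\be,\frac72)$ is admissible for $G$, as required.

Let $n=5$. Then $r=2$. The image of $Q$ in $\mr{PSL}_2(5)=A_5$ embeds in $S_4$ or $F_{20}$. By Table \ref{Table} and Lemma \ref{lem2c}, we obtain a weight at most $3<4\le2c$, with $\kappa\le3$.

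Let $n=9$. Then $r=4$. The image of $Q$ in $\mr{PSp}_4(3)$ lies in a non-parabolic maximal subgroup. By \cite{Atlas}, these are $2^4{:}A_5$, $S_6$ and $2.(A_4\wr C_2)$. In the first, $2^4$ is carried by the four-dimensional representation of $A_5$. A solvable subgroup of $S_6$ embeds in $S_4\wr C_2$ or $F_{20}$. So in each case $Q$ is covered by some $W\oplus\bQ^5$ with $\dim W\le6$. We obtain a weight at most $1+5\theta$, with $\kappa\le\frac{15}2$. This suffices because $2c\ge6$.

\medskip
Now let $p=2$. If $n=2$, then $G\le S_4$ and Table \ref{Table} applies. So assume that $k\ge2$.

\subsubsection*{Case 2: $Q$ preserves an orthogonal decomposition $A=A_1\perp\dots\perp A_t$ with $t\ge2$}
Then $\bC^n=(\bC^m)^{\otimes t}$, and $G$ permutes the factors transitively. Let $\Gamma\le\PGL_m(\bC)$ be the group induced on the first factor by its stabilizer. It contains $A_1$ as a minimal normal subgroup. It is primitive, since $A_1$ would act transitively and faithfully on the summands of a nontrivial decomposition, while $|A_1|=m^2$. By ($\mr{A}_t$), ($\mr{B}_m$) and Lemma \ref{lem2d}(1), we get $\kappa\le2mt-2\le2n-2$, and it is enough to prove that
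\begin{equation} \label{eq4d}
c(g)\ge\sum_\gamma b_\gamma,\qquad b_\gamma:=m(|\gamma|-1)+c(g_\gamma).
\end{equation}

The element $g$ is a tensor product over the cycles $\gamma$. Let $n_\gamma:=m^{|\gamma|}$ be the dimension of the factor belonging to $\gamma$, and let $c_\gamma$ be its value of $c$. Put $l:=|\gamma|$. This factor is conjugate to the cyclic shift composed with $h^{\otimes l}$, where $h$ is diagonal and $h^l$ represents $g_\gamma$. Each orbit of basis words under the shift contributes a given eigenvalue at most once. The constant words contribute the eigenvalues of $h^l$. So if there are $J$ orbits, then
$$c_\gamma\ge m^l-J+c(g_\gamma),\qquad m^l-J\ge\tfrac12(m^l-m).$$
For $(m,l)=(2,3)$ we have $J=4$. It follows that $c_\gamma\ge b_\gamma$ unless $m=l=2$. In that case $c_\gamma\ge b_\gamma-1\ge b_\gamma/2$.

Put $n'_\gamma:=8$ if $m=l=2$, and $n'_\gamma:=n_\gamma$ otherwise. By \eqref{eq4a}, $b_\gamma\le c(g)n'_\gamma/n$. We have $\sum_\gamma n'_\gamma\le\prod_\gamma n_\gamma=n$, unless $m=2$ and the cycle type is $(2)$ or $(2,1)$. For type $(2,1)$, call the cycles $\gamma$ and $\gamma'$. Then $c(g)\ge\max(b_\gamma,4b_{\gamma'})$ with $b_\gamma\le3$ and $b_{\gamma'}\in\{0,1\}$, which again gives \eqref{eq4d}.

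This leaves $n=4$, where $G\le S_4\wr C_2$. Table \ref{Table} gives the weight $\be+\frac\theta2a_W\le3$, with $\kappa=\frac72$. If $c(g)=1$, the inequalities above show that $g$ interchanges the two factors and $g_\gamma=1$. Then $a_W(g)=2$, so the weight is $1+\theta$, as required.

\subsubsection*{Case 3: $Q$ preserves no such decomposition}
For a normal subgroup of $Q$, the module $A$ is then homogeneous or the sum of two dual homogeneous components. So every abelian normal subgroup of $Q$ is cyclic and acts freely on $A\setminus\{0\}$.

Let $P$ be the Fitting subgroup of $Q$ and $Z$ its center. Then $|P|$ is odd and $C_Q(P)=Z\ne1$. By P.~Hall's theorem \cite[Section 1]{MW93}, $P$ is a central product of the cyclic group $Z$ and extraspecial groups. Thus $P/Z$ is abelian of order $f^2$, every prime factor of $f$ divides $|Z|$, and the faithful irreducible representations of $P$ have dimension $f$.

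Let $\Sigma:=\langle2,-1\rangle\le(\bZ/|Z|\bZ)^\times$ have order $2j$. The characters of $Z$ on $A\otimes\overline{\bF}_2$ are faithful and form one $\Sigma$-orbit. Each eigenspace has dimension $k/j$. Hence
\begin{equation} \label{eq4e}
jf\mid k\qquad\text{and}\qquad|Z|\text{ divides }2^j\pm1.
\end{equation}

\smallskip
\emph{Suppose that $f=1$.} Then $Q/Z$ embeds in $\Sigma$. For $g\in G$, let $o$ be the order of its image in $Q/Z$. It permutes the eigenspaces in cycles of length $o$. So $\dim A^g\le2k/o$, and \eqref{eq4b} gives $2c(g)\ge n-n^{1/o}$.

If $k=2$, then irreducibility forces $|Z|=5$ and $Q\le F_{20}$. The fourth row of Table \ref{Table} gives a weight at most $3$, with $\kappa=\frac52$. If $c(g)=1$, then $|A^g|\ge4$, so the image of $g$ in $Q$ has order at most $2$. Then $a_W(g)\le2$ and the weight is at most $1+\theta$.

Let $k\ge3$. The cyclic module $Z$ is carried by $\bQ[Q/Z]$, and $Q/Z$ is carried by $\bQ^2$. Lemma \ref{lem2c} gives $\kappa\le r/2+k+1\le2n-2$. It remains to check, for $g\notin A$, that
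$$w(g):=1+\tfrac12a_{W_A}(g)+k(1-1/o)\le2c(g).$$
\begin{itemize}
\item Let $o\ge3$. If $k\ge4$, then $w(g)\le1+n/2+k\le n-n^{1/3}$. If $k=3$, then $r=6$ and $o\in\{3,6\}$, so $w(g)\le7-3/o\le8-8^{1/o}$.
\item Let $o\le2$ and $g^o\notin A$. Then $A^g=0$, and $w(g)\le1+n/2+k/2\le n-1\le2c(g)$.
\item Let $o=2$ and $g^2\in A$. By the construction of $W_A$, the group $Z$ acts on it by faithful characters. So $g$ interchanges the eigenspaces in pairs, and $a_{W_A}(g)=r/2$. Then $w(g)\le1+n/4+k/2\le n-n^{1/2}$.
\end{itemize}

\emph{Suppose that $f>1$.} Starting from any nontrivial element of $Q$ and taking at most two commutators with elements of $P$, we reach a nontrivial element of $Z$. Each commutator at most doubles the codimension of the fixed space. So $A^g$ has codimension at least $k/2$ for $g\notin A$. If $k\ge9$, then $2c(g)\ge3n/4\ge4k+n/2$, which gives \eqref{eq4c}.

If $k\le8$, then \eqref{eq4e} forces $f=|Z|=3$ and $k\in\{3,6\}$. So $P$ is extraspecial of order $27$, and $Q$ is a $\{2,3\}$-group. For $k=6$ we have $r=12$, and \eqref{eq4c} holds because $30<32\le2c(g)$.

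Finally let $k=3$. Then $Z$ makes $A$ a unitary space over $\bF_4$, and
$$Q\le\mr{\Gamma U}_3(2)=3^{1+2}\rtimes\GL_2(3).$$
This group is a subgroup of the Weyl group $\mr{O}_6^-(2)$ of type $E_6$, and $A$ is the root lattice modulo $2$ \cite{Atlas}. Let $W_6$ be the corresponding faithful rational representation. Some composition factor of $W_6$ modulo $3$ is a simple $\GL_2(3)$-module on which $-1$ acts nontrivially. It is therefore $\bF_3^2$ or $\bF_3^2\otimes\det$. Twisting by $\det$ does not change the reduction modulo $2$. So by \eqref{eq2b}, we may assume that $W_6$ carries both $A$ and $3^{1+2}/Z$.

Thus $G$ is covered by $W:=W_6\oplus U\oplus\det\oplus\,\bQ^2$. This gives $\kappa=\frac{11}2$ and a weight at most $\frac{11}2$, which suffices when $c(g)\ge3$. If $g\notin A$ and $c(g)<3$, then \eqref{eq4b} gives $c(g)=2$ and $|A^g|\ge16$. So $g$ acts on $A$ as a unitary transvection or as a unitary reflection of order $3$. A transvection maps to $-1\in\GL_2(3)$, so $a_W(g)\le6$. A reflection has $a_{W_6}(g)=2$, so $a_W(g)\le4$. In both cases the weight is at most $1+3\theta$, while $2c(g)=4$. This proves ($\mr{B}_n$).

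\subsection{Linear groups} \label{Sub44}

We prove ($\mr{C}_n$). If $G$ is irreducible and primitive, then its subgroup of scalars is cyclic and is covered by the trivial module $\bQ$. Since $c\le a$, the claim follows from ($\mr{B}_n$) and Lemma \ref{lem2c}. This includes the case $n=1$.

If $G$ is irreducible and imprimitive, it permutes $t\ge2$ subspaces of dimension $m=n/t$, and
$$a(g)=m\,\ind(\overline g)+\sum_\gamma a(g_\gamma).$$
Apply Lemma \ref{lem2d}(1) with ($\mr{A}_t$) and ($\mr{C}_m$). The coefficient of $\ind(\overline g)$ is $\frac32\theta+2m-\frac32$, and
$$\kappa=\tfrac32(t-1)+t(2m-\tfrac32)=2n-\tfrac32.$$
This proves the first assertion. The second follows from Lemma \ref{lem2d}(2). The proof of Theorem \ref{thm4a} is complete. \qed

\section{Main theorems} \label{Sec5}

Theorem \ref{thm4a} treats one finite group at a time. To count all representations of a given dimension, we must also sum over twists by characters of unbounded order.

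\begin{theorem} \label{thm5a}
For every number field $K_0$ and every $n\ge1$, we have $N^{\irr}_{K_0,n}(X)\ll_{K_0,n,\ve}X^{2+\ve}$. With (Z), we have $N^{\irr}_{K_0,n}(X)\ll_{K_0,n}X^2$.
\end{theorem}

\begin{proof}
Each representation being counted is induced from a primitive solvable representation $\sigma$ of $G_K$ of dimension $m$. Here $K/K_0$ has degree $t=n/m$ and solvable Galois closure. The norm of the conductor of the induced representation is $\asymp D_K^m\nm\ff(\sigma)$, where $\ff(\sigma)$ is the conductor of $\sigma$. By ($\mr{A}_t$),
\begin{equation} \label{eq5a}
\sum_KD_K^{-3\theta/2-\ve}<\infty.
\end{equation}
The narrow class number $h_K^+$ is $O(D_K^{1/2+\ve})$.

Suppose first that $m=1$. There are $O(D_K^\ve Y)$ ideals of norm at most $Y$ in $K$. This follows from Landau's ideal theorem when $Y$ exceeds a large power of $D_K$, and from the divisor bound otherwise. There are at most $h_K^+\nm\ff$ characters of conductor $\ff$. So the contribution is
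$$\ll\sum_{D_K\ll X}D_K^{1/2+\ve}(X/D_K)^2.$$
By \eqref{eq5a}, this is $O(X^{2+\ve})$, and it is $O(X^2)$ if $\theta<1$.

Now let $m\ge2$. By Jordan's theorem, the projective image $G$ of $\sigma$ lies in one of finitely many conjugacy classes. Fix $G$ and a surjection $\varphi:G_K\to G$. The lifts of $\varphi$ are the twists $\sigma_0\otimes\chi$ of one lift $\sigma_0$.

Let $\fp$ be a prime of norm $q$, and let $i\ge0$. We claim that if $\sigma_0\otimes\chi$ has conductor exponent $i$ at $\fp$, then there are at most $mq^{\lfloor i/m\rfloor}$ possibilities for the restriction of $\chi$ to the inertia group. Indeed, the decomposition group has an irreducible constituent $\tau$ in $\sigma_0$ such that $\tau\otimes\chi$ has exponent at most $i\dim\tau/m$. Then $\tau\otimes\chi$ is trivial on the upper ramification groups of index greater than $i/m-1$. The quotient of two such characters, for the same $\tau$, has exponent at most $\lfloor i/m\rfloor$. This proves the claim. For $i=0$ there is at most one possibility.

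Let $s\ge3/2$, and sum $q^{-is}$ over $i$ and over these restrictions. The result is always at most $1+O(q^{-s})$. If $\fp\nmid|G|$ ramifies in $\varphi$, then $i\ge c(g_\fp)$ and $1\le c(g_\fp)<m$, so the result is $O(q^{-sc(g_\fp)})$. The restrictions to all inertia groups determine $\chi$ up to $h_K^+$ choices. By ($\mr{B}_m$), for $s>2\theta$ we obtain
$$\sum_\sigma\nm\ff(\sigma)^{-s}\ll h_K^+\sum_\varphi\nm_{sc-\ve\be}(\varphi)^{-1}\ll D_K^{2m-3/2+\ve}.$$
After increasing $\theta$, it follows from \eqref{eq5a} that $\sum_K\sum_\sigma(D_K^m\nm\ff(\sigma))^{-s}$ converges for $s>2\theta$. So the contribution of $m\ge2$ is $O(X^{2\theta+\ve})$.
\end{proof}

\begin{theorem} \label{thm5b}
For every $n\ge1$,
$$X^2(\log X)^{n-1}\ll_nN_n^{\sol}(X)\ll_{n,\ve}X^{2+\ve}.$$
With (Z), we have $N_n^{\sol}(X)\sim c_nX^2(\log X)^{n-1}$, and only $O_n(X^2(\log X)^{n-2})$ of these representations are non-abelian or self-dual.
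\end{theorem}

\begin{proof}
The conductor is multiplicative on direct sums. So the upper bound follows from Theorem \ref{thm5a}.

There are $\sim\frac{18}{\pi^4}X^2$ characters of $G_\bQ$ with conductor at most $X$. By partial summation (see \cite[Lemma 3.1]{Wan21}), the number of ordered $n$-tuples of characters whose conductors have product at most $X$ is asymptotic to
$$\left(\frac{18}{\pi^4}\right)^n\frac{2^{n-1}}{(n-1)!}X^2(\log X)^{n-1}.$$
Tuples with a repeated entry are negligible. Dividing by $n!$ recovers Rohrlich's count \eqref{eq1a} of the abelian representations, and gives the lower bound.

A non-abelian representation has at most $n-1$ irreducible constituents. With (Z), Theorem \ref{thm5a} therefore shows that there are $O(X^2(\log X)^{n-2})$ solvable ones. A self-dual abelian representation is a sum of characters of order at most $2$ and of pairs $\chi\oplus\overline\chi$. Each of these two families has $O(X)$ members of conductor at most $X$. So there are $O(X^{1+\ve})$ self-dual abelian representations.
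\end{proof}

\begin{theorem} \label{thm5c}
Let $H\le\GL_n(\bZ)$ be a finite solvable group which commutes with a subfield of $\mr{M}_n(\bQ)$ of degree $d$. Then $N_n^{\tor}(X;H)\ll_{n,\ve}X^{2\theta/d+\ve}$. If $|H|$ is odd, then $N_n^{\tor}(X;H)\ll_{n,\ve}X^{\theta+\ve}$.
\end{theorem}

\begin{proof}
The number $N_n^{\tor}(X;H)$ is at most the number of $\varphi:G_\bQ\twoheadrightarrow H$ with $\nm_a(\varphi)\le X$. The eigenspaces of the subfield decompose $\bC^n$ into $d$ Galois conjugate representations of $H$. If $W$ is one of them, then $W$ is faithful and $a=d\,a_W$. The first bound follows from Theorem \ref{thm4a} applied to $H\le\GL(W)$.

If $|H|$ is odd, then no nontrivial irreducible character of $H$ is real. So $\bC^n$ is the sum of a trivial representation and $W\oplus\overline W$ for some faithful $W$. Then $a=2a_W$, and the second bound follows in the same way. Finally, $\GL_n(\bZ)$ has finitely many conjugacy classes of finite subgroups, so the constants can be chosen independently of $H$.
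\end{proof}

\begin{thebibliography}{BSTTTZ20}
\bibitem[Alb20]{Alb20} B. Alberts, The weak form of Malle's conjecture and solvable groups, Res. Number Theory 6 (2020).
\bibitem[AC86]{AC86} G. Amit and D. Chillag, On a question of Feit concerning character values of finite solvable groups, Pacific J. Math. 122 (1986), 257--261.
\bibitem[Atlas]{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, Atlas of finite groups, Oxford University Press, 1985.
\bibitem[Bha05]{Bha05} M. Bhargava, The density of discriminants of quartic rings and fields, Ann. of Math. 162 (2005), 1031--1063.
\bibitem[Bha10]{Bha10} M. Bhargava, The density of discriminants of quintic rings and fields, Ann. of Math. 172 (2010), 1559--1591.
\bibitem[BSTTTZ20]{BSTTTZ20} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves, J. Amer. Math. Soc. 33 (2020), 1087--1099.
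\bibitem[DH71]{DH71} H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields II, Proc. Roy. Soc. London Ser. A 322 (1971), 405--420.
\bibitem[EV05]{EV05} J. S. Ellenberg and A. Venkatesh, Counting extensions of function fields with bounded discriminant and specified Galois group, in Geometric methods in algebra and number theory, Progr. Math. 235, Birkh\"auser, 2005, 151--168.
\bibitem[EV07]{EV07} J. S. Ellenberg and A. Venkatesh, Reflection principles and bounds for class group torsion, Int. Math. Res. Not. (2007), rnm002.
\bibitem[HB97]{HB97} D. R. Heath-Brown, The density of rational points on cubic surfaces, Acta Arith. 79 (1997), 17--30.
\bibitem[Isa84]{Isa84} I. M. Isaacs, Characters of $\pi$-separable groups, J. Algebra 86 (1984), 98--128.
\bibitem[Kar17]{Kar17} A. Karnataki, Self-dual Artin representations of dimension three (with an appendix by D. E. Rohrlich), J. Number Theory 173 (2017).
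\bibitem[Kl\"u06]{Klu06} J. Kl\"uners, The number of $S_4$-fields with given discriminant, Acta Arith. 122 (2006), 185--194.
\bibitem[Lan97]{Lan97} R. P. Langlands, Representations of abelian algebraic groups, Pacific J. Math. 181 (1997), 231--250.
\bibitem[Lee21]{Lee21} J. Lee, Counting algebraic tori over $\bQ$ by Artin conductor, arXiv preprint, 2021.
\bibitem[Lee23]{Lee23} J. Lee, Counting 3-dimensional algebraic tori over $\bQ$, J. Number Theory (2023).
\bibitem[Lee26]{Lee26} J. Lee, An upper bound for counting algebraic tori over $\bQ$ by Artin conductor, arXiv:2608.03651.
\bibitem[LO23]{LO23} R. J. Lemke Oliver, Uniform exponent bounds on the number of primitive extensions of number fields, arXiv:2311.06947.
\bibitem[LOT22]{LOT22} R. J. Lemke Oliver and F. Thorne, Upper bounds on number fields of given degree and bounded discriminant, Duke Math. J. 171 (2022), 3077--3087.
\bibitem[Liu26]{Liu26} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.
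\bibitem[MW93]{MW93} O. Manz and T. R. Wolf, Representations of solvable groups, London Math. Soc. Lecture Note Ser. 185, Cambridge University Press, 1993.
\bibitem[Ope26]{Ope26} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\mr{Re}\,s>7/8$, preprint, 2026, github.com/openai/math.
\bibitem[Roh13]{Roh13} D. E. Rohrlich, Self-dual Artin representations, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013, 455--499.
\bibitem[Tsi12]{Tsi12} J. Tsimerman, Brauer--Siegel for arithmetic tori and lower bounds for Galois orbits of special points, J. Amer. Math. Soc. 25 (2012), 1091--1117.
\bibitem[Wan21]{Wan21} J. Wang, Malle's conjecture for $S_n\times A$ for $n=3,4,5$, Compos. Math. 157 (2021), 83--121.
\end{thebibliography}

\end{document}
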